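\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}

\title{Discriminant-free density estimates for Kummer extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a log-free estimate for the number of prime ideals modulo which two given algebraic numbers are $q$-th powers for some large prime $q$ dividing $\N\kp-1$, and a logarithmically averaged estimate for one number. Both are uniform over all number fields, neither involves the discriminant, and the proofs use no $L$-functions. They give proofs of Artin's conjecture in rank at least two from the prime ideal theorem, and in rank one, for logarithmic density, from any uniform zero-free half-plane. These two applications also follow from the Extended Riemann Hypothesis, a proof of which has recently been reported.
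\end{abstract}

\section{Introduction and Statement of Results}

In 1927, Artin conjectured that an integer $a$ which is neither $-1$ nor a square is a primitive root for a positive proportion of the primes. Assuming the Extended Riemann Hypothesis (ERH) for Dedekind zeta functions, Hooley \cite{Hooley} proved this and found the proportion. The conjecture is a severe test of field uniformity in the Chebotarev density theorem, because it involves fields whose degree is a power of the primes being counted.

To describe the problem in general, let $K$ be a number field of degree $n_K$ and absolute discriminant $D_K$, and let $\Gamma\subset K^\times$ be a finitely generated group of rank $r\geq1$. Let $\cP_\Gamma$ be the set of prime ideals $\kp$ of $K$ such that $\N\kp$ is a rational prime and every element of $\Gamma$ is a unit at $\kp$. For $\kp\in\cP_\Gamma$, let $i_\Gamma(\kp)$ be the index of the image of $\Gamma$ in $(\mathcal O_K/\kp)^\times$. For a prime $q$, put
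\[
\Theta_\Gamma(x;q)=\sum_{\substack{\kp\in\cP_\Gamma,\ \N\kp\leq x\\ q\mid i_\Gamma(\kp)}}\log\N\kp .
\]
The primes in this sum split completely in the Kummer extension $K(\zeta_q,\Gamma^{1/q})$. To count the primes with $i_\Gamma(\kp)=1$, one must show that large $q$ rarely occur. For fixed $K$ and $\Gamma$, three classical tools are available.
\begin{itemize}
\item The effective Chebotarev density theorem \cite{LO}. Under ERH it handles $q$ almost as large as $x^{1/2}$. With the classical zero-free region it reaches only a small power of $\log x$.
\item The Brun--Titchmarsh inequality, which uses only that $\N\kp\equiv1\bmod q$. It gives
\begin{equation}\label{BT}
\Theta_\Gamma(x;q)\ll n_Kx/q\qquad(q\leq x^{1/2}),
\end{equation}
and so it narrowly fails on any range $x^{\eta}<q\leq x^{1/2}$.
\item A bound for the number of primes modulo which $\Gamma$ is small \cite{Hooley,Matthews,GM}. This handles $q>x^{1/(r+1)+\epsilon}$.
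\end{itemize}

Under ERH, Hooley's theorem was extended to general $K$ and $\Gamma$ by Lenstra \cite{Lenstra}; see also Pappalardi \cite{Pappalardi}. Without information on zeros, the third tool shows that $\Gamma$ has at least $(\N\kp)^{r/(r+1)-\epsilon}$ elements modulo almost every $\kp$. The refinements of Erd\H{o}s and Murty \cite{EM} leave this exponent unchanged. Log-free zero density estimates for Hecke $L$-functions, such as that of Thorner and Zaman \cite{TZ}, do not close the gap. They apply once $x$ exceeds a power of the discriminant of the base field, and the discriminant of $\Q(\zeta_q)$ is $q^{q-2}$.

The analytic situation changed in 2026. OpenAI \cite{OAI1} obtained a zero-free half-plane for Dirichlet $L$-functions, and proved the infinitude assertion in Artin's conjecture \cite{OAI2}. The preprints \cite{CT,Liu1} give a half-plane for all Dedekind zeta functions:
\begin{equation}\label{QRH}
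\text{there is a $\theta<1$ such that $\zeta_L(s)\neq0$ for $\mathrm{Re}(s)>\theta$ and every number field $L$.}
\end{equation}
This extends the first tool to $q\leq x^{1-\theta-\epsilon}$. Most recently, a proof of ERH itself has been reported; see the account in \cite{Report}, and \cite{Liu2} for totally real and CM fields. We have not examined that proof and do not use it.

Our aim is to treat the intermediate range of $q$ without $L$-functions, and with no dependence on $D_K$. Write $P^+(n)$ for the largest prime factor of $n$, with $P^+(1)=1$, and write $h$ for the absolute logarithmic Weil height. The first main result is a log-free estimate in rank two.

\begin{thm}\label{Main2}
Let $K$ be a number field and $H\geq1$. Let $\Gamma$ be generated by two multiplicatively independent elements of $K^\times$ of height at most $H$. If $x\geq2$ and $z\geq1$, then
\[
\sum_{\substack{\kp\in\cP_\Gamma,\ \N\kp\leq x\\ P^+(i_\Gamma(\kp))>z}}\log\N\kp\ll \frac{n_KHx}{z^{1/7}},
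\]
with an absolute, computable implied constant.
\end{thm}

The second main result concerns a group generated by one element $\alpha$, for which we write $\cP_\alpha$, $i_\alpha$ and $\Theta_\alpha$.

\begin{thm}\label{Main1}
Let $K$ be a number field and $H\geq1$. Suppose that $\alpha\in K^\times$ is not a root of unity and that $h(\alpha)\leq H$. If $0<\eta\leq\frac13$ and $x\geq16$, then
\[
\sum_{\substack{\kp\in\cP_\alpha,\ \N\kp\leq x\\ P^+(i_\alpha(\kp))>(\N\kp)^\eta}}\frac{\log\N\kp}{\N\kp}\ll_\eta \frac{n_KH\log x}{\sqrt{\log\log x}},
\]
with a computable implied constant depending only on $\eta$.
\end{thm}

To state the consequences for a fixed field, let $P(z)$ be the product of the primes up to $z$, and define
\[
\theta_\Gamma(x)=\sum_{\substack{\kp\in\cP_\Gamma,\ \N\kp\leq x\\ i_\Gamma(\kp)=1}}\log\N\kp,
\qquad
\delta_\Gamma=\lim_{z\to\infty}\sum_{d\mid P(z)}\frac{\mu(d)}{[K(\zeta_d,\Gamma^{1/d}):K]}.
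\]
For $K=\Q$ and $\Gamma=\langle2\rangle$, the number $\delta_\Gamma$ is Artin's constant $0.3739\ldots$.

\begin{cor}\label{Artin}
Fix a number field $K$ and an element $\alpha\in K^\times$ which is not a root of unity.
\begin{enumerate}
\item If $\Gamma\subset K^\times$ is finitely generated of rank at least two, then $\theta_\Gamma(x)=(\delta_\Gamma+o(1))x$.
\item For each $\epsilon>0$, the primes $\kp$ modulo which $\alpha$ has order at most $(\N\kp)^{1-\epsilon}$ have logarithmic density zero.
\item If \eqref{QRH} holds and $\Gamma=\langle\alpha\rangle$, then
\[
\lim_{X\to\infty}\frac1{\log X}\int_1^X\Big|\frac{\theta_\Gamma(x)}{x}-\delta_\Gamma\Big|\frac{dx}{x}=0.
\]
\end{enumerate}
\end{cor}

\begin{remarks} $ $
\begin{itemize}
\item For a fixed field, we fall short of going beyond ERH. Every assertion of Corollary \ref{Artin} follows from ERH by the arguments of Hooley and Lenstra, with natural density in (2) and (3). Granting the reported proof of ERH, only the proofs of these assertions are new. Part (1) uses just Theorem \ref{Main2} and the prime ideal theorem in fixed fields. Part (2) passes the exponent $\frac12$ without any zero-free region.
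\item What we do not know how to obtain from ERH is the uniformity in Theorems \ref{Main2} and \ref{Main1}. The error term which ERH gives for $\Theta_\Gamma(x;q)$ is at least $x^{1/2}\log D_K$, and this exceeds the trivial bound once $\log D_K>n_Kx^{1/2}$. The theorems persist in that range. Because of the factor $n_K$, they are informative there only for fields with many prime ideals of small norm.
\end{itemize}
\end{remarks}

Both theorems rest on one observation. Suppose that $\N\kp=p$ and $q\mid i_\Gamma(\kp)$, and put $m=(p-1)/q$. Then
\begin{equation}\label{key}
m\equiv-1/q\pmod{\kp}\qquad\text{and}\qquad \gamma^m\equiv1\pmod{\kp}\quad(\gamma\in\Gamma).
\end{equation}
Let $\alpha,\beta\in\Gamma$, and let $R$ be a polynomial vanishing at the points $(n,\alpha^n,\beta^n)$ for $n$ in a long interval. By \eqref{key}, the value $R(b-1/q,\alpha^b,\beta^b)$ is divisible by all the primes $\kp$ belonging to $q$. If there are too many of them, the value is zero. The same $R$ serves for all $q$ of a given size, and a zero estimate shows that it cannot vanish in this way for many $q$.

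In rank one this argument is slightly weaker than \eqref{BT}, and two further steps are needed. We make the order of vanishing at $(n,\alpha^n)$ proportional to $1/n$, so that a range of $k$ dyadic intervals of primes costs only $\sqrt{k}$ times as much as one interval. We also confine $b$ to a residue class for which the relevant $n$ have no small prime factor.

Polynomials vanishing at $(n,\alpha^n)$ come from Schneider's method in transcendence theory. The use of Frobenius congruences in auxiliary constructions goes back to Stepanov and to Dobrowolski \cite{Dobrowolski}. The present work was prompted by their use in the exclusion of Landau--Siegel zeros \cite{OAI3,Kerr}. The weights $1/n$ resemble those in Gallagher's larger sieve, and the restriction on $b$ is a form of the $W$-trick of Green and Tao.

Section \ref{Aux} fixes notation and collects four lemmas. In Section \ref{Proof2} we deduce Theorem \ref{Main2} from Proposition \ref{Prop2}, which is proved in Section \ref{Detect}. Theorem \ref{Main1} is proved in Section \ref{Proof1}, and Corollary \ref{Artin} in Section \ref{ProofArtin}.

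\section{Auxiliary Estimates}\label{Aux}

\subsection{Notation}
The following conventions are in force.
\begin{itemize}
\item The letters $p$ and $q$ denote rational primes, and $p=\N\kp$ whenever $\kp$ is present.
\item For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $d_v=[L_v:\Q_v]/[L:\Q]$.
\item For a nonzero vector $\bc\in L^U$, we put $|\bc|_v=\max_i|c_i|_v$ and $h(\bc)=\sum_vd_v\log|\bc|_v$. This height is independent of $L$ and invariant under scaling.
\item $\varpi_\kp\in K$ is a uniformizer at $\kp$.
\end{itemize}
Before Section \ref{ProofArtin}, implied constants never depend on $K$, $\Gamma$ or $H$.

\subsection{Heights}
We avoid the discriminant by using the absolute form of Siegel's lemma.

\begin{lem}\label{Siegel}
Let $\ba_1,\dots,\ba_E\in\overline{\Q}^{\,U}$ be nonzero, with $U\geq2E$. There is a nonzero $\bc\in\overline{\Q}^{\,U}$ such that $\bc\cdot\ba_i=0$ for all $i$ and
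\[
h(\bc)\leq\frac2U\sum_{i=1}^Eh(\ba_i)+\log U+1.
\]
\end{lem}
\begin{proof}
Let $h_2$ be the height formed with Euclidean norms at the archimedean places, extended to subspaces through Pl\"ucker coordinates. By Zhang's theorem on successive minima, in the form of \cite[Lemme 4.7]{DP}, a subspace $S\subset\overline{\Q}^{\,U}$ of dimension $d\geq1$ contains a nonzero $\bc$ with
\[
h_2(\bc)\leq h_2(S)/d+\tfrac12\log d+1 .
\]
Take $S$ to be the space of solutions, so that $d\geq U/2$. Duality and Hadamard's inequality give $h_2(S)\leq\sum_i(h(\ba_i)+\frac12\log U)$. The lemma follows because $h\leq h_2$.
\end{proof}

\begin{lem}\label{Liouville}
Let $L/K$ be a finite extension and $\bc\in L^U$. Let $\bw\in K^U$ have a coordinate equal to $1$, and suppose that $\bc\cdot\bw\neq0$. Let $\mathcal S$ be a finite set of prime ideals of $K$, and let $\nu_\kp\geq0$ be such that
\[
|\bc\cdot\bw|_v\leq|\bc|_v\,|\varpi_\kp|_v^{\nu_\kp}\qquad(\kp\in\mathcal S,\ v\mid\kp).
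\]
Then $\sum_{\kp\in\mathcal S}\nu_\kp\log\N\kp\leq n_K(h(\bc)+h(\bw)+\log U)$.
\end{lem}
\begin{proof}
We have $|\bc\cdot\bw|_v\leq|\bc|_v|\bw|_v$ at finite places, and the same bound with a factor $U$ at infinite places. Above $\mathcal S$ we use the hypothesis and $|\bw|_v\geq1$ instead. Since $\sum_{v\mid\kp}d_v\log|\varpi_\kp|_v=-n_K^{-1}\log\N\kp$, the claim is the product formula for $\bc\cdot\bw$.
\end{proof}

\subsection{A Zero Estimate}

\begin{lem}\label{Zero}
Let $W$ be a positive integer, and let $\gamma_1,\dots,\gamma_N$ be nonzero complex numbers whose $W$-th powers are distinct. Let $r_1,\dots,r_N$ be polynomials of degree less than $T$, not all zero, and put
\[
f(u,b)=\sum_{l=1}^Nr_l(u)\gamma_l^{\,b}.
\]
Let $A\geq2N$ be an integer. Let $\cQ$ be the set of primes $q$ such that $f(b-1/q,b)=0$ for all $b$ in some progression of $A$ integers with common difference $W$. Then $\#\cQ\leq 2NT/A$.
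\end{lem}
\begin{proof}
By discarding terms and decreasing $N$, we may assume that every $r_l$ is nonzero. Consider
\[
\Delta(u)=\det\big(r_l(u+eW)\gamma_l^{\,eW}\big)_{0\leq e<N,\ 1\leq l\leq N}.
\]
Its degree is at most $d=\sum_l\deg r_l<NT$. The coefficient of $u^d$ is the product of the leading coefficients of the $r_l$ and the Vandermonde determinant of the $\gamma_l^W$. Hence $\Delta\neq0$.

Let $q\in\cQ$, and let $b$ be one of the first $A-N+1$ terms of its progression. At $u=b-1/q$, the matrix annihilates the nonzero vector $(\gamma_l^{\,b})_l$, so $\Delta(b-1/q)=0$. Distinct pairs $(b,q)$ give distinct numbers $b-1/q$. Therefore $(A-N+1)\#\cQ\leq NT$.
\end{proof}

\subsection{Small Subgroups}
We record a uniform version of the third classical tool.

\begin{lem}\label{Small}
Let $r\in\{1,2\}$, and let $\Gamma$ be generated by $r$ multiplicatively independent elements of height at most $H$, where $H\geq1$. For $V>0$,
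\[
\sum_{\substack{\kp\in\cP_\Gamma\\ \#(\Gamma\bmod\kp)\leq V}}\log\N\kp\ll n_KHV^{1+1/r}.
\]
\end{lem}
\begin{proof}
We may assume that $V\geq1$. There are more than $V$ products of the generators with exponents in $[0,V^{1/r}]$, so two of them agree modulo any $\kp$ in the sum. Thus $\gamma\equiv1\bmod\kp$ for one of $O(V)$ elements $\gamma\neq1$ with $h(\gamma)\leq rHV^{1/r}$. Each such $\gamma$ contributes at most $n_Kh(\gamma-1)\leq n_K(h(\gamma)+\log2)$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{Proof2}

The theorem follows from a power saving over \eqref{BT} for most $q$. Throughout this section and the next, $\Gamma=\langle\alpha,\beta\rangle$ is as in Theorem \ref{Main2}, and $Q_0$ is a large absolute constant.

\begin{prop}\label{Prop2}
Let $Q_0\leq Q\leq x^{2/5}$. For all but $O(Q^{6/7})$ primes $q\in(Q,2Q]$,
\[
\Theta_\Gamma(x;q)\ll n_KHxQ^{-8/7}\log Q.
\]
\end{prop}

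\subsubsection*{Proof of Theorem \ref{Main2} from Proposition \ref{Prop2}}
At most $n_K$ prime ideals lie above a rational prime, so Chebyshev's estimate settles the case $z<Q_0$. Assume that $z\geq Q_0$.

Let $z\leq Q\leq x^{2/5}$. The interval $(Q,2Q]$ contains $O(Q/\log Q)$ primes, all less than $x^{1/2}$. We apply \eqref{BT} to the exceptional ones and Proposition \ref{Prop2} to the others, obtaining
\[
\sum_{Q<q\leq2Q}\Theta_\Gamma(x;q)\ll n_KHxQ^{-1/7}+Q^{6/7}\cdot\frac{n_Kx}{Q}\ll n_KHxQ^{-1/7}.
\]
Summing over $Q=2^kz$ shows that the $\kp$ with $z<P^+(i_\Gamma(\kp))\leq x^{2/5}$ contribute $O(n_KHxz^{-1/7})$.

The remaining $\kp$ have $i_\Gamma(\kp)>y$, where $y=\max\{z,x^{2/5}\}$. By Lemma \ref{Small}, they contribute $O(n_KH(x/y)^{3/2})$. Since $y^{19/14}\geq x^{1/2}$, we have $(x/y)^{3/2}\leq xy^{-1/7}\leq xz^{-1/7}$. \qed

\section{Detecting Power Residues}\label{Detect}

\subsection{Setup}
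We now prove Proposition \ref{Prop2}. Put
\[
M=\lceil x/Q\rceil,\qquad J=\lceil Q^{2/7}\rceil,\qquad T=\lceil MQ^{-1/7}\rceil,\qquad A=\lfloor MQ^{-3/7}\rfloor,\qquad U=TJ^2.
\]
Since $M\geq Q^{3/2}$ and $Q$ is large,
\begin{equation}\label{sizes2}
U\geq4M,\qquad M^2\leq T^2J,\qquad 2J^2\leq A\leq M,\qquad AJ\leq2T,\qquad\log U\ll T.
\end{equation}
For a rational number $u$ and an integer $b$, define
\[
\bw(u,b)=\Big(\binom ut\alpha^{bj}\beta^{bk}\Big)_{0\leq t<T,\ 0\leq j,k<J}\in K^U .
\]
The coordinate with $t=j=k=0$ equals $1$.

\subsection{An Auxiliary Polynomial}
For $1\leq n\leq2M$, the binomial coefficients in $\bw(n,n)$ are integers of size at most $4^M$. Hence
\[
h(\bw(n,n))\leq M\log4+2nJH\ll MJH.
\]
By Lemma \ref{Siegel} and \eqref{sizes2}, there is a nonzero vector $\bc$, with coordinates in a finite extension of $K$, such that
\begin{equation}\label{aux2}
\bc\cdot\bw(n,n)=0\quad(1\leq n\leq2M),\qquad h(\bc)\ll\frac{M^2JH}{TJ^2}+\log U\ll HT.
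\end{equation}
This vector does not depend on $q$.

Next, let $q\in(Q,2Q]$ be prime and let $1\leq b\leq A$. The number $\binom{b-1/q}{t}$ is integral at every prime other than $q$, and its $q$-adic valuation is $-t-v_q(t!)\geq-2t$. Its absolute value is at most $\binom{b+t}{t}\leq2^{b+t}$. Therefore
\begin{equation}\label{test2}
h(\bw(b-1/q,b))\leq2T\log q+(A+T)\log2+2AJH\ll HT\log Q.
\end{equation}

\subsection{Proof of Proposition \ref{Prop2}}
Call a prime $q\in(Q,2Q]$ exceptional if $\bc\cdot\bw(b-1/q,b)=0$ for all $1\leq b\leq A$. The $J^2$ numbers $\alpha^j\beta^k$ are distinct, so Lemma \ref{Zero} applies with $N=J^2$ and $W=1$. The number of exceptional primes is thus at most $2J^2T/A\ll Q^{6/7}$.

Suppose that $q$ is not exceptional, and choose $1\leq b\leq A$ with $\bc\cdot\bw(b-1/q,b)\neq0$. Let $\kp$ be counted by $\Theta_\Gamma(x;q)$, with $p>T$, and put $n=b+(p-1)/q$. Then $n\leq2M$. The polynomials $\binom ut$ with $t<T$ have $p$-integral coefficients, so \eqref{key} gives the coordinatewise congruence
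\[
\bw(b-1/q,b)\equiv\bw(n,n)\pmod\kp .
\]
By \eqref{aux2}, it follows that $|\bc\cdot\bw(b-1/q,b)|_v\leq|\bc|_v|\varpi_\kp|_v$ for all $v\mid\kp$. Lemma \ref{Liouville}, \eqref{aux2} and \eqref{test2} show that these primes contribute $O(n_KHT\log Q)$ to $\Theta_\Gamma(x;q)$. The primes with $p\leq T$ contribute $O(n_KT)$. As $T\ll xQ^{-8/7}$, the proposition is proved. \qed

\section{Rank One: Many Scales at Once}\label{Proof1}

In this section $\alpha$, $H$ and $\eta$ are as in Theorem \ref{Main1}, and implied constants may depend on $\eta$. Let $x$ be large in terms of $\eta$, and put
\[
B=x^{\eta/4},\qquad \cL=\frac{\log x}{\sqrt{\log\log x}},\qquad
S(q)=\sum_{\substack{\kp\in\cP_\alpha,\ x<\N\kp\leq Bx\\ q\mid i_\alpha(\kp)}}\frac{\log\N\kp}{\N\kp}.
\]

\begin{prop}\label{Prop1}
Let $x^\eta\leq Q\leq x^{2/3}$. For all but $O(B^3\log^2x)$ primes $q\in(Q,2Q]$,
\[
S(q)\ll n_KH\cL/Q .
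\]
\end{prop}

\subsection{Preliminaries}
Put
\[
M=x/Q,\qquad Y=BM,\qquad T=\big\lceil Y/\sqrt{\log\log x}\,\big\rceil,\qquad J=\lceil B\log x\rceil ,
\]
and let $W$ be the product of the primes up to $\frac\eta8\log x$. The estimates of Chebyshev and Mertens give
\[
W\leq B,\qquad \varphi(W)/W\ll1/\log\log x .
\]
Note also that $M\geq x^{1/3}\geq B^4$. Define
\[
\cN=\{n\in\mathbb Z:\ M/3\leq n\leq2Y,\ (n,W)=1\},\qquad \nu(n)=\lfloor 2Y/n\rfloor .
\]
For $n\in\cN$ we have $Y/n\leq\nu(n)\leq6B<\min\{T,J\}$. Divide $[M/3,2Y]$ into blocks of length $W$. Each contains at most $\varphi(W)$ elements of $\cN$, and $M/3\geq W$, so
\begin{equation}\label{sieve}
\sum_{n\in\cN}\frac1n\ll\frac{\varphi(W)}W\log x\ll\frac{\log x}{\log\log x}.
\end{equation}

\begin{lem}\label{aux1}
There is a nonzero polynomial
\[
R(u,y)=\sum_{0\leq t<T}\ \sum_{0\leq j<J}c_{t,j}u^ty^j
\]
with algebraic coefficients which vanishes to order at least $\nu(n)$ at $(n,\alpha^n)$ for every $n\in\cN$, and whose coefficient vector satisfies $h(\bc)\ll HY\cL$.
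\end{lem}
\begin{proof}
The conditions are
\[
\sum_{t\geq k,\ j\geq l}c_{t,j}\binom tk\binom jl n^{t-k}\alpha^{nj}=0\qquad(n\in\cN,\ \ k,l\geq0,\ \ k+l<\nu(n)).
\]
Their number is at most $\sum_{n\in\cN}\nu(n)^2\ll Y^2/M=BY$. There are $TJ\geq BY\cL$ unknowns, which is more than twice as many when $x$ is large.

Each equation belonging to $n$ has a nonzero coefficient vector, of height at most
\[
T\log(2n)+J\log2+nJH\ll nJH,
\]
because $T\log(2n)\ll Y\log x\leq MJ\leq3nJ$. Lemma \ref{Siegel} and \eqref{sieve} now give a solution with
\[
h(\bc)\ll\frac1{TJ}\sum_{n\in\cN}\nu(n)^2\,nJH+\log x
\ll\frac{HY^2}{T}\sum_{n\in\cN}\frac1n+\log x\ll HY\cL.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{Prop1}}
Every prime $q\in(Q,2Q]$ is coprime to $W$. Call an integer $b$ admissible for $q$ if
\[
1\leq b\leq Y/J\qquad\text{and}\qquad qb\equiv1\pmod W.
\]
Call $q$ exceptional if $R(b-1/q,\alpha^b)=0$ for every admissible $b$. The admissible integers form a progression of difference $W$ with at least $A=\lfloor Y/(JW)\rfloor$ terms. Since $M\geq B^4$, we have $A\gg B^3/\log x$, and so $A\geq2J$. The numbers $\alpha^{jW}$ are distinct. By Lemma \ref{Zero}, the number of exceptional primes is at most
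\[
2JT/A\ll J^2W\ll B^3\log^2x.
\]

Suppose that $q$ is not exceptional, and choose an admissible $b$ with $R(b-1/q,\alpha^b)\neq0$. This value equals $\bc\cdot\bw$, where $\bw=((b-1/q)^t\alpha^{bj})_{t,j}$ satisfies
\begin{equation}\label{test1}
h(\bw)\leq T\log(qb)+JbH\ll HY\cL .
\end{equation}

Let $\kp$ be counted by $S(q)$. Put $m=(p-1)/q$ and $n=m+b$. Then
\[
b\leq M/\log x\leq M/3\leq m\leq Y,
\]
so $M/3\leq n\leq2Y$ and $n\leq2p/Q$. Moreover $qn=p+(qb-1)\equiv p\bmod W$, and $p>W$. Hence $n\in\cN$, and
\[
\nu(n)\geq\frac Yn\geq\frac{YQ}{2p}.
\]
Let $v\mid\kp$, and expand $R$ about $(n,\alpha^n)$. This point is integral at $\kp$, so all coefficients of the expansion have $v$-adic absolute value at most $|\bc|_v$. Those of total degree less than $\nu(n)$ vanish. By \eqref{key}, both $(b-1/q)-n$ and $\alpha^b-\alpha^n$ are divisible by $\kp$. Consequently
\[
|R(b-1/q,\alpha^b)|_v\leq|\bc|_v\,|\varpi_\kp|_v^{\nu(n)}.
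\]
Lemma \ref{Liouville}, Lemma \ref{aux1} and \eqref{test1} yield $\frac12YQ\,S(q)\ll n_KHY\cL$, as required. \qed

\subsection{Proof of Theorem \ref{Main1}}
Let $x^\eta\leq Q\leq x^{2/3}$. For exceptional $q$, we sum over all integers congruent to $1$ modulo $q$ and obtain $S(q)\ll n_K(\log x)^2/Q$. Since $\log Q\gg\log x$ and $Q\geq B^4$, Proposition \ref{Prop1} gives
\[
\sum_{Q<q\leq2Q}S(q)\ll\frac{n_KH\cL}{\log Q}+\frac{n_KB^3\log^4x}{Q}\ll\frac{n_KH\cL}{\log x}.
\]
The range $x^\eta<q\leq x^{2/3}$ is covered by $O(\log x)$ such intervals.

If $\N\kp\leq Bx$ and $i_\alpha(\kp)>x^{2/3}$, then $\alpha$ has order at most $Bx^{1/3}\leq x^{5/12}$ modulo $\kp$. By Lemma \ref{Small}, the sum of $\log\N\kp$ over these primes is $O(n_KHx^{5/6})$. We conclude that
\begin{equation}\label{window}
\sum_{\substack{\kp\in\cP_\alpha,\ x<\N\kp\leq x^{1+\eta/4}\\ P^+(i_\alpha(\kp))>x^\eta}}\frac{\log\N\kp}{\N\kp}\ll\frac{n_KH\log x}{\sqrt{\log\log x}}\qquad(x\geq x_0(\eta)).
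\end{equation}

Given $X\geq16$, apply \eqref{window} to those $x_k\geq x_0(\eta)$ with $\log x_k=(1+\eta/4)^{-k}\log X$ and $k\geq1$. The function $y/\log y$ increases for $y\geq e$, so
\[
\frac{\log x_k}{\sqrt{\log\log x_k}}\leq(1+\eta/4)^{-k/2}\frac{\log X}{\sqrt{\log\log X}}.
\]
These bounds form a convergent geometric series. The primes not covered have bounded norm and contribute $O(n_K)$. This proves the theorem with $X$ in place of $x$. \qed

\begin{remark}
With $W=1$ and $T=\lceil Y\rceil$, the argument gives $S(q)\ll n_KH(\log x)/Q$, which is no better than the Brun--Titchmarsh inequality. The final saving comes entirely from \eqref{sieve}.
\end{remark}

\section{Artin's Conjecture}\label{ProofArtin}

In this section we prove Corollary \ref{Artin}. Implied constants may depend on $K$, $\Gamma$, $\alpha$ and $\theta$.

\subsection{Preliminaries}
Let $\theta_{\Gamma,z}(x)$ be the sum of $\log\N\kp$ over $\kp\in\cP_\Gamma$ with $\N\kp\leq x$ and $(i_\Gamma(\kp),P(z))=1$. For fixed $d$ and all but finitely many $\kp\in\cP_\Gamma$, we have $d\mid i_\Gamma(\kp)$ exactly when $\kp$ splits completely in $K(\zeta_d,\Gamma^{1/d})$. For fixed $z$, the prime ideal theorem in these fields gives
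\begin{equation}\label{fixedz}
\theta_{\Gamma,z}(x)=(\delta_{\Gamma,z}+o(1))x,\qquad \delta_{\Gamma,z}=\sum_{d\mid P(z)}\frac{\mu(d)}{[K(\zeta_d,\Gamma^{1/d}):K]}.
\end{equation}
Thus $\delta_{\Gamma,z}$ is nonnegative and nonincreasing in $z$, and the limit $\delta_\Gamma$ exists. The difference $\theta_{\Gamma,z}(x)-\theta_\Gamma(x)$ counts only primes with $P^+(i_\Gamma(\kp))>z$.

\begin{lem}\label{halfplane}
Suppose that \eqref{QRH} holds with $\frac12\leq\theta<1$, and put $\sigma=(1+\theta)/2$. For all large primes $q$ and all $x\geq1$,
\[
\Theta_\alpha(x;q)\ll x/q^2+x^\sigma\log q .
\]
\end{lem}
\begin{proof}
Let $L=K(\zeta_q,\alpha^{1/q})$. For large $q$ we have $q\nmid D_K$, and $\alpha$ is not a $q$-th power in $K$. Hence $[L:K]=q(q-1)$. Only $q$ and a fixed finite set of primes ramify in $L$, so Hensel's bound for the different gives
\[
\log D_L\leq n_L\sum_{p\mid D_L}\log(pn_L)\ll q^2\log q .
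\]
By \cite[Lemmas 5.4 and 5.6]{LO}, the function $\zeta_L$ has $O(\log D_L+n_L\log(|t|+2))$ nontrivial zeros $\rho$ with $|\mathrm{Im}(\rho)-t|\leq1$. Up to an error of the same size, $\zeta_L'/\zeta_L(\sigma+it)$ is the sum of $1/(\sigma+it-\rho)$ over these zeros. By \eqref{QRH}, each term is bounded. Mellin inversion and a shift of the contour to $\mathrm{Re}(s)=\sigma$ therefore give
\[
\sum_\kn\Lambda_L(\kn)e^{-\N\kn/x}=x+O(x^\sigma q^2\log q),
\]
where $\Lambda_L$ is the von Mangoldt function of $L$. Every $\kp$ counted by $\Theta_\alpha(x;q)$ lies below $q(q-1)$ primes of $L$ of the same norm, and the lemma follows.
\end{proof}

\subsection{Proof of Corollary \ref{Artin}}

\subsubsection{Rank at least two}
Choose a subgroup $\Gamma'\subset\Gamma$ generated by two multiplicatively independent elements. Since $i_\Gamma(\kp)$ divides $i_{\Gamma'}(\kp)$, Theorem \ref{Main2} gives
\[
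0\leq\theta_{\Gamma,z}(x)-\theta_\Gamma(x)\ll xz^{-1/7}.
\]
Apply \eqref{fixedz}, and let $x$ and then $z$ tend to infinity. This proves (1).

\subsubsection{Orders}
Fix $0<\eta\leq\frac13$. By Theorem \ref{Main1}, we may discard the primes with $P^+(i_\alpha(\kp))>p^\eta$. Suppose that $\kp$ is one of the remaining primes, that $x^{1/2}<p\leq x$, and that $\alpha$ has order at most $p^{1-\epsilon}$ modulo $\kp$. For large $x$,
\[
\sum_{q\leq x^\eta}\ \sum_{\substack{k\geq1\\ q^k\mid p-1}}\log q\geq\log i_\alpha(\kp)\geq\frac\epsilon3\log x.
\]
Sum the left side over all $p\leq x$. Using the Brun--Titchmarsh inequality when $q^k\leq x^{1/2}$, and the bound $x/q^k$ otherwise, we find that the total is
\[
\ll\frac{x}{\log x}(\eta\log x+1)+x^{1/2+\eta}.
\]
The primes in question therefore have upper density $O(\eta/\epsilon)$, and the same bound holds for their upper logarithmic density. Letting $\eta\to0$ proves (2).

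\subsubsection{Rank one}
We may assume that $\theta\geq\frac12$. Take $\sigma$ as in Lemma \ref{halfplane}, put $\eta=(1-\sigma)/2$, and fix a large $z$. Let $E(x)$ be the sum of $\log\N\kp$ over $\kp\in\cP_\alpha$ with $\N\kp\leq x$ and $P^+(i_\alpha(\kp))>(\N\kp)^\eta$. Then
\[
0\leq\theta_{\Gamma,z}(x)-\theta_\Gamma(x)\leq\sum_{z<q\leq x^\eta}\Theta_\alpha(x;q)+E(x)\ll\frac xz+x^{1-\eta}+E(x).
\]
The integral $\int_1^XE(x)x^{-2}\,dx$ is at most the sum in Theorem \ref{Main1} taken up to $X$, so it is $o(\log X)$. Together with \eqref{fixedz}, this gives
\[
\limsup_{X\to\infty}\frac1{\log X}\int_1^X\Big|\frac{\theta_\Gamma(x)}x-\delta_\Gamma\Big|\frac{dx}x\leq\delta_{\Gamma,z}-\delta_\Gamma+O(1/z).
\]
Letting $z\to\infty$ proves (3). \qed

\begin{thebibliography}{99}

\bibitem{CT}
Cureton and J.~Thorner (investigators).
\newblock Report: A quasi-Riemann hypothesis for Dedekind zeta functions.
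\newblock Axiom Math preprint, hexagon:2610.00200v2, 2026.

\bibitem{DP}
S.~David and P.~Philippon.
\newblock Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 28:489--543, 1999.

\bibitem{Dobrowolski}
E.~Dobrowolski.
\newblock On a question of Lehmer and the number of irreducible factors of a polynomial.
\newblock {\em Acta Arith.}, 34:391--401, 1979.

\bibitem{EM}
P.~Erd\H{o}s and M.~R. Murty.
\newblock On the order of $a$ (mod $p$).
\newblock In {\em Number theory (Ottawa, 1996)}, volume~19 of {\em CRM Proc. Lecture Notes}, pages 87--97. Amer. Math. Soc., 1999.

\bibitem{Report}
Fair balancing of numbers under the doubling rule.
\newblock Preprint, arXiv:2612.34504, 2026.

\bibitem{GM}
R.~Gupta and M.~R. Murty.
\newblock A remark on Artin's conjecture.
\newblock {\em Invent. Math.}, 78:127--130, 1984.

\bibitem{Hooley}
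C.~Hooley.
\newblock On Artin's conjecture.
\newblock {\em J. Reine Angew. Math.}, 225:209--220, 1967.

\bibitem{Kerr}
B.~Kerr.
\newblock A simpler proof that there are no Landau--Siegel zeros.
\newblock Preprint, arXiv:2610.21099, 2026.

\bibitem{LO}
J.~C. Lagarias and A.~M. Odlyzko.
\newblock Effective versions of the Chebotarev density theorem.
\newblock In {\em Algebraic number fields (Durham, 1975)}, pages 409--464. Academic Press, 1977.

\bibitem{Lenstra}
H.~W. Lenstra, Jr.
\newblock On Artin's conjecture and Euclid's algorithm in global fields.
\newblock {\em Invent. Math.}, 42:201--224, 1977.

\bibitem{Liu1}
B.~Liu.
\newblock Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis.
\newblock Preprint, arXiv:2610.26835, 2026.

\bibitem{Liu2}
B.~Liu.
\newblock On the Extended Riemann Hypothesis for totally real and CM fields.
\newblock Preprint, arXiv:2612.00545, 2026.

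\bibitem{Matthews}
C.~R. Matthews.
\newblock Counting points modulo $p$ for some finitely generated subgroups of algebraic groups.
\newblock {\em Bull. London Math. Soc.}, 14:149--154, 1982.

\bibitem{OAI1}
OpenAI.
\newblock The Quasi-Riemann Hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$.
\newblock Preprint, \url{github.com/openai/math}, 2026.

\bibitem{OAI2}
OpenAI.
\newblock Primitive roots for every admissible integer base.
\newblock Preprint, \url{github.com/openai/math}, 2026.

\bibitem{OAI3}
OpenAI.
\newblock Uniform exclusion of Landau--Siegel zeros.
\newblock Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Pappalardi}
F.~Pappalardi.
\newblock On the $r$-rank Artin conjecture.
\newblock {\em Math. Comp.}, 66:853--868, 1997.

\bibitem{TZ}
J.~Thorner and A.~Zaman.
\newblock Explicit results on the distribution of zeros of Hecke $L$-functions.
\newblock Preprint, 2015.

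\end{thebibliography}
\end{document}
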